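\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\Hy{\mathbb H}
\newcommand\cP{\mathcal P}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\diam{\operatorname{diam}}
\newcommand\mass{\operatorname{mass}}
\newcommand\vol{\operatorname{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Pattern rigidity]{Pattern rigidity without cocompactness or periodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Schwartz proved that a quasi-isometry of $\Hy^{n+1}$, $n\ge2$, which matches two cocompact periodic patterns of geodesics is close to an isometry. We show that neither cocompactness nor periodicity is needed. In real and complex hyperbolic spaces, rigidity holds for the patterns of every discrete group with recurrent geodesic flow, and for all invariant random patterns of finite intensity. In particular, a finitely generated Kleinian group is pattern rigid exactly when its limit set is the sphere. For maps that only send one pattern of geodesics into another, we obtain the sharp bound on the dilatation. The proofs use a mass attached to the small members of a pattern, which every non-conformal linear map strictly increases.
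\end{abstract}

\maketitle

\section{Introduction}

\noindent
Let $X$ be a real hyperbolic space of dimension $n+1\ge3$, or a complex hyperbolic space of complex dimension $m+1\ge 2$. We normalize the largest sectional curvature to be $-1$. The volume growth exponent of $X$ is then $Q=n$ or $Q=2m+2$, respectively. Let $S$ be the sphere at infinity and $G$ the identity component of the isometry group. The boundary maps of isometries are called \emph{M\"obius maps}. The boundary maps of quasi-isometries are the quasiconformal homeomorphisms of $S$.

Denote by $\cK$ the space of proper closed subsets of $S$ with at least two points, with the Hausdorff topology. A \emph{pattern} is a non-empty set $\cP\subseteq\cK$ such that, for each $\epsilon>0$, only finitely many members of $\cP$ have spherical diameter at least $\epsilon$. If every member is a pair of points, we speak of a \emph{pattern of geodesics}. The \emph{hull} of $P\in\cK$ is the union of all geodesics of $X$ with both endpoints in $P$.

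Let $\Gamma$ be a discrete group of isometries of $X$. A \emph{$\Gamma$-pattern} is a pattern consisting of finitely many $\Gamma$-orbits such that, for each member $P$ and each $R>0$, the $R$-neighborhood of the hull of $P$ has finite volume modulo the stabilizer of $P$ in $\Gamma$. The basic example is the set of lifts of finitely many closed geodesics of $\Gamma\backslash X$.

Schwartz \cite{Sch} proved that, for cocompact groups $\Gamma$ and $\Gamma'$ acting on real hyperbolic space, a quasiconformal map which takes a $\Gamma$-pattern of geodesics onto a $\Gamma'$-pattern of geodesics is M\"obius. In contrast to Mostow's theorem, the map need not be equivariant. Statements of this kind enter the quasi-isometric study of graphs of groups \cite{MSW}. Schwartz's theorem was extended to limit sets of quasiconvex subgroups by Biswas and Mj \cite{BM} and by Biswas \cite{Bi}; see also \cite{Mj} for Poincar\'e duality groups. In all of these results the ambient group is cocompact.

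The equivariant theory has long been free of this restriction. By work of Sullivan \cite{Su2} and Agard \cite{Agd}, a quasiconformal conjugacy between discrete groups acting on $\Hy^{n+1}$ is M\"obius as soon as
\begin{equation}\label{eq:div}
\sum_{\gamma\in\Gamma}e^{-Q\,d_X(o,\gamma o)}=\infty ,
\end{equation}
where $o\in X$ is a base point. We call a discrete group satisfying \eqref{eq:div} \emph{recurrent}. All lattices are recurrent. So are many groups of infinite covolume, such as doubly degenerate surface groups. One is led to ask whether pattern rigidity holds in the same generality. As far as we know this has been open, and our first result answers it.

\begin{theorem}\label{T:groups}
Let $\Gamma$ and $\Gamma'$ be recurrent groups, $\cP$ a $\Gamma$-pattern, and $\cP'$ a $\Gamma'$-pattern. If $F\colon S\to S$ is quasiconformal and $F(\cP)=\cP'$, then $F$ is M\"obius, and $\Gamma$ and $F^{-1}\Gamma'F$ are commensurable.
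\end{theorem}

For finitely generated groups in dimension three this gives a complete answer.

\begin{corollary}\label{C:klein}
Let $\Gamma$ be a finitely generated discrete group of isometries of $\Hy^3$ and $\cP$ a $\Gamma$-pattern. Then every quasiconformal map preserving $\cP$ is M\"obius if and only if the limit set of $\Gamma$ is the whole sphere.
\end{corollary}

A pattern can be rigid without having any symmetry. An \emph{invariant random pattern} is a random pattern whose law is $G$-invariant. Its \emph{intensity} is the measure $\nu(E)=\mathbb E\,\#(\cP\cap E)$ on $\cK$. We say that the intensity is \emph{finite} if $\nu$ is finite on compact subsets of $\cK$. Examples are Poisson processes of geodesics or of totally geodesic hyperplanes, and the Brownian loop soup on the Riemann sphere \cite{LW}.

\begin{theorem}\label{T:random}
Let $\cP$ and $\cP'$ be invariant random patterns of finite intensity, coupled in any way. Then almost surely every quasiconformal map $F$ with $F(\cP)=\cP'$ is M\"obius.
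\end{theorem}

Up to a factor there is only one $G$-invariant Radon measure on the space of geodesics, the Liouville measure $\cL$. So the intensity of a random pattern of geodesics is described by a number. This number controls maps that are only assumed to send one pattern \emph{into} another. We write $K(F)$ for the outer dilatation of $F$, defined in Section~\ref{S:mass}.

\begin{theorem}\label{T:sharp}
Let $\cP$ and $\cP'$ be ergodic invariant random patterns of geodesics with intensities $\lambda\cL$ and $\lambda'\cL$, where $0<\lambda,\lambda'<\infty$, coupled in any way. Then almost surely every quasiconformal map $F$ with $F(\cP)\subseteq\cP'$ satisfies
\[
K(F)\le\sqrt{\lambda'/\lambda}.
\]
For all $\lambda'\ge\lambda$ there is an example with equality.
\end{theorem}

Finally, a bound on the dilatation survives when there is no invariant measure at all. We assume instead that the pattern is \emph{sparse}, which is a form of uniform discreteness, and \emph{spanning}, which says that near every point it has members pointing in all directions. The precise definitions are given in Section~\ref{S:det}.

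\begin{theorem}\label{T:det}
Let $\cP$ be an $R$-spanning pattern and $\cP'$ a $D$-sparse pattern. Then every quasiconformal map $F$ with $F(\cP)\subseteq\cP'$ satisfies $K(F)\le C$, where $C$ depends only on $X$, $R$, and $D$. In particular, the quasiconformal symmetries of a sparse spanning pattern form a uniformly quasiconformal group.
\end{theorem}

Here ``spanning'' cannot be weakened to ``coarsely dense'' (Remark~\ref{R:shear}). Our method needs differentiability on $S$. It does not address pattern rigidity for general Gromov hyperbolic groups, nor for groups that act conservatively on $S$ but fail \eqref{eq:div}.

Let us describe the argument. As in Mostow's proof and in \cite{Sch}, we magnify $F$ at a point of differentiability and obtain a linear map $A$. Without cocompactness the magnified patterns need not stay in a compact family, and in infinite covolume they may be invisible at most scales. We therefore do not take a limit of the patterns. Instead we add up their counting measures over all scales and normalize. Such averaging is familiar from the scenery flow of fractal geometry \cite{BF}. Since $F$ is a bijection between the patterns, the resulting measures correspond under $A$ exactly, up to the normalization. Ergodic theory shows that both measures are isotropic, and this forces $A$ to be conformal.

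In Section~\ref{S:mass} we define the mass of a measure on $\cK$ and prove the inequality behind the last step. Section~\ref{S:tangent} introduces tangent measures of patterns, and Section~\ref{S:equi} establishes their existence. Theorems~\ref{T:groups}--\ref{T:sharp} are proved in Section~\ref{S:proofs}, and Theorem~\ref{T:det} in Section~\ref{S:det}.

\section{The mass of an invariant measure}\label{S:mass}

\noindent
We begin with notation. Write $S=N\cup\{\infty\}$, where $N=\R^n$ in the real case, and $N=\C^m\times\R$ is the Heisenberg group in the complex case. The group $N$ is written multiplicatively, with identity $0$, and acts on itself by left translations. Let $V=\R^n$ or $V=\C^m$, let $q=\dim_\R V$, and let $\pi\colon N\to V$ be the natural homomorphism.

Let $\|\cdot\|$ be the Euclidean norm or the Kor\'anyi gauge $\|(z,s)\|=(|z|^4+s^2)^{1/4}$. Balls and diameters in $N$ refer to the metric $d(x,y)=\|x^{-1}y\|$. Haar measure on $N$ is denoted by $|\cdot|$; a ball of radius $r$ has measure proportional to $r^Q$. The group $G$ contains the translations, the dilations $a_t$ by the factor $e^t$, and the rotation group $M=SO(n)$ or $M=U(m)$. The group $M$ is transitive on the unit sphere of $V$.

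A \emph{linear map} of $N$ is a continuous automorphism $A$ that commutes with the dilations. We extend it to $S$ by $A(\infty)=\infty$. It induces a linear map $L$ of $V$. Its Lipschitz constant is $\|L\|$, and its Jacobian is $J_A=|\det L|^{Q/q}$. We set
\[
K(A)=\|L\|^Q/J_A\ge1 .
\]
We call $A$ \emph{conformal} if $K(A)=1$, that is, if all singular values of $L$ are equal.

The following facts are classical; see \cite{Va} for the real case and \cite{Pa} for the complex case.

\begin{theorem}\label{T:qc}
Let $F\colon S\to S$ be quasiconformal.
\begin{itemize}
\item[(i)] The maps $F$ and $F^{-1}$ preserve sets of measure zero.
\item[(ii)] For almost every $x\in S$ the following holds. If $g,g'\in G$ satisfy $g(0)=x$ and $g'(0)=F(x)$, then the maps
\begin{equation}\label{eq:Ft}
F_t=a_t\circ g'^{-1}\circ F\circ g\circ a_{-t}
\end{equation}
converge locally uniformly on $N$, as $t\to\infty$, to a linear map $A$. The number $K_F(x)=K(A)$ does not depend on $g$ and $g'$.
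\item[(iii)] Let $K(F)$ be the essential supremum of $K_F$. If $K(F)=1$, then $F$ is M\"obius.
\end{itemize}
\end{theorem}

Let $\cK_0$ be the space of compact subsets of $N$ with at least two points. It is an open subset of the compact space of all non-empty closed subsets of $S$. A subset of $\cK_0$ is relatively compact in $\cK_0$ exactly when its members lie in a fixed ball and have diameters bounded below. Countably many $G$-translates of $\cK_0$ cover $\cK$.

A Radon measure on $\cK_0$ is \emph{homogeneous} if it is invariant under translations and dilations. If $\nu$ is homogeneous and $A$ is linear, then $A_*\nu$ is homogeneous. A measure on $\cK_0$ is \emph{isotropic} if it is the restriction of a non-zero $G$-invariant Radon measure on $\cK$. Such a measure is non-zero, homogeneous, and $M$-invariant.

A \emph{size function} is a translation invariant Borel function $f\colon\cK_0\to[0,\infty)$ such that $f(a_tP)=e^tf(P)$ and $f\le C\diam$ for some constant $C$. A \emph{marking} is a Borel map $b\colon\cK_0\to N$ that commutes with translations and dilations and satisfies $b(P)\in P$. For example, one can let $b(P)$ be the lexicographically smallest point of $P$, with the central coordinate last in the Heisenberg case.

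\begin{lemma}\label{L:mass}
Let $\nu$ be homogeneous and $f$ a size function. Then the number
\[
\mass_\nu(f)=\frac{\nu\{P: b(P)\in E,\ f(P)>1\}}{|E|}
\]
is finite. It does not depend on the marking $b$, nor on the Borel set $E\subseteq N$ with $0<|E|<\infty$. There is a finite measure $\kappa$ on $\cK_0$, independent of $f$, such that
\begin{equation}\label{eq:kappa}
\mass_\nu(f)=\int f^Q\,d\kappa .
\end{equation}
Moreover, for every linear map $A$,
\begin{equation}\label{eq:transf}
\mass_{A_*\nu}(f)=J_A^{-1}\mass_\nu(f\circ A).
\end{equation}
\end{lemma}

\begin{proof}
Fix a marking $b$, and let $\Sigma=\{P: b(P)=0,\ \diam P=1\}$. The map $(y,r,P)\mapsto y\cdot a_{\log r}P$ is a Borel isomorphism of $N\times(0,\infty)\times\Sigma$ onto $\cK_0$. In these coordinates, translation invariance shows that $\nu$ is the product of Haar measure and a measure on $(0,\infty)\times\Sigma$. Dilation invariance then gives
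\[
\nu=dy\otimes Qr^{-Q-1}dr\otimes\kappa
\]
for a measure $\kappa$ on $\Sigma$. This measure is finite, because $B(0,1)\times[1,2]\times\Sigma$ corresponds to a relatively compact set. Integration over $r>1/f(P)$ gives \eqref{eq:kappa}. It also gives finiteness and independence of $E$.

Let $b'$ be a second marking. Define a measure $\theta$ on $N\times N$ by
\[
\theta(E\times E')=\nu\{P: f(P)>1,\ b(P)\in E,\ b'(P)\in E'\}.
\]
It is invariant under the diagonal action of $N$. Since $N$ is unimodular, Fubini's theorem gives
\[
|E|\,\theta(E\times N)=\int_N\theta(E\times yE)\,dy
=\int_N\theta(y^{-1}E\times E)\,dy=|E|\,\theta(N\times E).
\]
So $b$ and $b'$ define the same number.

Finally, $b'(P)=A^{-1}b(AP)$ is a marking, and
\[
A_*\nu\{b\in E,\ f>1\}=\nu\{b'\in A^{-1}E,\ f\circ A>1\}.
\]
As $|A^{-1}E|=J_A^{-1}|E|$, we obtain \eqref{eq:transf}.
\end{proof}

We apply this to the size function $w(P)=\diam\pi(P)$, and define the \emph{mass} of $\nu$ as $\mass(\nu)=\mass_\nu(w)$.

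\begin{lemma}\label{L:strict}
Let $\nu$ be isotropic and $A$ linear. Then
\[
\mass(A_*\nu)\ge\mass(\nu)>0,
\]
and the first inequality is strict unless $A$ is conformal.
\end{lemma}

\begin{proof}
We first show that the set $Z=\{P\in\cK_0: w(P)=0\}$ is $\nu$-null. In the real case it is empty. In the complex case, fix $P\in\cK$ and two points of $P$. If $gP\in Z$, then $g^{-1}(\infty)$ lies on the boundary circle of the complex geodesic through these two points. So $\{g\in G: gP\in Z\}$ has Haar measure zero. Fubini's theorem and $G$-invariance now give $\nu(Z)=0$. Since $\nu\ne0$, it follows that $\mass(\nu)>0$.

For $k\in M$ we have $k_*\nu=\nu$. Hence \eqref{eq:kappa} and \eqref{eq:transf} give
\begin{equation}\label{eq:rot}
\mass(A_*\nu)=\mass((Ak)_*\nu)=J_A^{-1}\int w(AkP)^Q\,d\kappa(P).
\end{equation}
Given $P$, choose a difference $v$ of two points of $\pi(P)$ with $|v|=w(P)$. Then $w(AkP)\ge|Lkv|$. Let $dk$ be the Haar probability measure of $M$. Since $Q\ge2$, Jensen's inequality gives
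\[
\int_M w(AkP)^Q\,dk\ge\Bigl(\int_M|Lkv|^2\,dk\Bigr)^{Q/2}
=\Bigl(\frac{\operatorname{tr}L^*L}{q}\Bigr)^{Q/2}w(P)^Q .
\]
Averaging \eqref{eq:rot} over $M$, we conclude that
\[
\mass(A_*\nu)\ge\Bigl(\frac{\operatorname{tr}L^*L}{q\,|\det L|^{2/q}}\Bigr)^{Q/2}\mass(\nu).
\]
The quotient in parentheses is the ratio of the arithmetic and geometric means of the squared singular values of $L$. It is at least $1$, with equality only if $A$ is conformal.
\end{proof}

\begin{corollary}\label{C:linear}
Let $\nu$ and $\nu'$ be isotropic and $A$ linear. If $A_*\nu=c\nu'$ for some $c>0$, then $A$ is conformal.
\end{corollary}

\begin{proof}
Lemma~\ref{L:strict}, applied to $\nu'$ and $A^{-1}$, gives $c^{-1}\mass(\nu)\ge\mass(\nu')$. Thus $\mass(A_*\nu)=c\mass(\nu')\le\mass(\nu)$. Now apply the lemma to $\nu$ and $A$.
\end{proof}

It is important that $c$ is arbitrary here. In infinite covolume we will have no control of the normalizing factors.

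\section{Tangent measures of patterns}\label{S:tangent}

\noindent
Let $\cP$ be a pattern, $g\in G$, and $T>0$. We define a measure $m_{g,T}$ on $\cK_0$ by
\[
m_{g,T}(\phi)=\int_0^T\sum_{P\in\cP}\phi(a_tg^{-1}P)\,dt,
\qquad\phi\in C_c(\cK_0).
\]
Here and below, $\phi$ is extended by zero to all non-empty closed subsets of $S$. The sets $P$ that contribute have spherical diameters bounded below, so there are only finitely many of them. Hence $m_{g,T}$ is a Radon measure.

A non-zero Radon measure $\nu$ on $\cK_0$ is a \emph{tangent measure} of $\cP$ at $g$ if there are numbers $c(T)\to\infty$ such that
\[
m_{g,T}(\phi)/c(T)\to\nu(\phi)\quad\text{as }T\to\infty
\]
for all $\phi\in C_c(\cK_0)$. We call $c(T)$ the \emph{normalization}. Any two tangent measures at $g$ are proportional. We say that $\cP$ is \emph{equidistributed} if it has an isotropic tangent measure at almost every $g\in G$.

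\begin{lemma}\label{L:transfer}
Let $F\colon S\to S$ be a homeomorphism and $g,g'\in G$. Suppose that the maps $F_t$ in \eqref{eq:Ft} converge locally uniformly on $N$ to a linear map $A$. If $\nu$ is a tangent measure of $\cP$ at $g$, then $A_*\nu$ is a tangent measure of $F(\cP)$ at $g'$, with the same normalization.
\end{lemma}

\begin{proof}
The family $F(\cP)$ is a pattern, because $F$ is uniformly continuous.

For each $r>0$ and all large $t$, a degree argument shows that $F_t(B(0,2r))$ contains $A(B(0,r))$. As $F_t$ is injective, it maps the complement of $B(0,2r)$ into the complement of $A(B(0,r))$. Therefore $F_t\to A$ uniformly on $S$, and hence also $F_t^{-1}\to A^{-1}$ uniformly on $S$.

Let $\phi\in C_c(\cK_0)$. By the previous paragraph, $\phi\circ F_t\to\phi\circ A$ uniformly. Moreover, for large $t$ all these functions are supported in one compact subset of $\cK_0$. Choose a non-negative $\psi\in C_c(\cK_0)$ that equals $1$ on this set. Given $\epsilon>0$, there is $t_0$ such that
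\[
|\phi\circ F_t-\phi\circ A|\le\epsilon\psi\quad\text{for }t\ge t_0 .
\]

Let $m'_{g',T}$ be the measures associated with $F(\cP)$. Since $a_tg'^{-1}F=F_ta_tg^{-1}$, we obtain
\[
|m'_{g',T}(\phi)-m_{g,T}(\phi\circ A)|\le C+\epsilon\,m_{g,T}(\psi).
\]
Here $C$ accounts for the times $t\le t_0$ and does not depend on $T$. Divide by $c(T)$, let $T\to\infty$, and then let $\epsilon\to0$. This gives $m'_{g',T}(\phi)/c(T)\to\nu(\phi\circ A)$.
\end{proof}

\begin{proposition}\label{P:rigid}
Let $\cP$ and $\cP'$ be equidistributed patterns. Then every quasiconformal map $F$ with $F(\cP)=\cP'$ is M\"obius.
\end{proposition}

\begin{proof}
We apply Fubini's theorem to the fibration $G\to S$, $g\mapsto g(0)$. It shows that for almost every $x\in S$ there is $g\in G$ with $g(0)=x$ at which $\cP$ has an isotropic tangent measure $\nu$. The same is true for $\cP'$. So by Theorem~\ref{T:qc}\,(i), for almost every $x$ there is also $g'\in G$ with $g'(0)=F(x)$ at which $\cP'$ has an isotropic tangent measure $\nu'$.

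Suppose that $x$ has both properties and satisfies Theorem~\ref{T:qc}\,(ii). Let $A$ be the corresponding linear map. By Lemma~\ref{L:transfer}, both $A_*\nu$ and $\nu'$ are tangent measures of $\cP'$ at $g'$. They are therefore proportional, and $A$ is conformal by Corollary~\ref{C:linear}. Thus $K(F)=1$, and $F$ is M\"obius by Theorem~\ref{T:qc}\,(iii).
\end{proof}

\section{Equidistribution}\label{S:equi}

\noindent
We use the following results from ergodic theory.

\begin{itemize}
\item[(a)] If $\Gamma$ is recurrent, then the geodesic flow of $\Gamma\backslash X$ is conservative with respect to Liouville measure, and the limit set of $\Gamma$ is $S$. This is part of the Hopf--Tsuji--Sullivan theorem \cite{Su1}; see \cite{Ro} for a version that includes the complex case.

\item[(b)] Let $\tau$ be a conservative measure-preserving transformation of a metric space that is covered by countably many open sets of finite measure. Let $u$ be a measurable $\tau$-invariant function. Then there is a set of full measure on which $u(x)=u(y)$ whenever the distance between $\tau^jx$ and $\tau^jy$ tends to $0$. This is Coud\`ene's form of the Hopf argument \cite{Co}.

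\item[(c)] Consider a conservative ergodic flow that preserves a $\sigma$-finite measure. Let $\Phi,\Phi_0\in L^1$ with $\Phi_0\ge0$ and $\int\Phi_0>0$. Then along almost every orbit $\int_0^T\Phi_0\,dt\to\infty$, and the ratio $\int_0^T\Phi\,dt\big/\int_0^T\Phi_0\,dt$ tends to $\int\Phi\big/\int\Phi_0$. This is Hopf's ratio ergodic theorem; see \cite{Aa}.

\item[(d)] If $G$ acts ergodically on a probability space and preserves the measure, then the subgroup $\{a_t\}$ acts ergodically. This is Moore's theorem \cite{Mo}.
\end{itemize}

To identify a tangent measure, it suffices to test a fixed countable family of functions $\phi$. Indeed, there is a countable family in $C_c(\cK_0)$ such that every element of $C_c(\cK_0)$ is a uniform limit of members with supports in a common compact set. We may also require that each compact set admits a non-negative member that equals $1$ on it.

\begin{proposition}\label{P:groups}
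If $\Gamma$ is recurrent, then every $\Gamma$-pattern $\cP$ is equidistributed.
\end{proposition}

\begin{proof}
After passing to a subgroup of finite index, we may assume $\Gamma\subseteq G$. We equip $\Gamma\backslash G$ with Haar measure and with the metric induced by a left-invariant Riemannian metric on $G$.

The flow $\Gamma g\mapsto\Gamma ga_{-t}$ is an extension of the geodesic flow by a compact group. By (a) it is conservative, and so are its time-one map and the inverse of this map. Let $u$ be a measurable function that is invariant under the flow. By (b), applied to these two maps, $u$ is almost everywhere invariant under the right actions of the expanding and the contracting horospherical subgroups. These subgroups generate $G$, so $u$ is essentially constant. Thus the flow is ergodic.

For a Borel set $E\subseteq\cK$ define
\begin{equation}\label{eq:nu}
\nu(E)=\int_{\Gamma\backslash G}\#\{P\in\cP: g^{-1}P\in E\}\,dg .
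\end{equation}
This measure is non-zero. It is $G$-invariant, because $G$ is unimodular.

If $E$ is compact, then there is $R$ such that the hull of each member of $E$ meets $B_X(o,R)$. So $g^{-1}P\in E$ implies that $go$ lies in the $R$-neighborhood $U_R(P)$ of the hull of $P$. Let $P_1,\dots,P_l$ represent the orbits in $\cP$, with stabilizers $\Gamma_1,\dots,\Gamma_l$. Unfolding \eqref{eq:nu} gives
\[
\nu(E)=\sum_{i=1}^l\int_{\Gamma_i\backslash G}\chi_E(g^{-1}P_i)\,dg
\le C\sum_{i=1}^l\vol\bigl(\Gamma_i\backslash U_R(P_i)\bigr)<\infty .
\]
Hence the restriction of $\nu$ to $\cK_0$ is isotropic.

For $\phi\in C_c(\cK_0)$ set $\Phi(\Gamma g)=\sum_{P\in\cP}\phi(g^{-1}P)$. Then $\Phi$ is integrable with integral $\nu(\phi)$, and
\[
m_{g,T}(\phi)=\int_0^T\Phi(\Gamma ga_{-t})\,dt .
\]
Fix $\phi_0\ge0$ with $\nu(\phi_0)=1$. By (c), for almost every $g$ the measure $\nu$ is a tangent measure at $g$, with normalization $c(T)=m_{g,T}(\phi_0)$.
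\end{proof}

\begin{proposition}\label{P:random}
An invariant random pattern $\cP$ of finite intensity $\nu$ is almost surely equidistributed. If its law is ergodic, then almost surely $\nu|\cK_0$ is a tangent measure at almost every $g\in G$, with normalization $c(T)=T$.
\end{proposition}

\begin{proof}
Suppose first that the law is ergodic. For $\phi\in C_c(\cK_0)$, the random variable $\sum_{P\in\cP}\phi(P)$ is integrable with mean $\nu(\phi)$. By (d) and Birkhoff's theorem, the assertion holds almost surely at the identity of $G$. By invariance of the law, it holds almost surely at each fixed $g$. Fubini's theorem now shows that almost surely it holds at almost every $g$.

In the general case we decompose the law into $G$-ergodic components. Since $\cK$ is exhausted by a sequence of compact sets, almost every component has finite intensity, and the first part applies to it.
\end{proof}

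\section{Proof of Theorems~\ref{T:groups}--\ref{T:sharp}}\label{S:proofs}

\begin{proof}[Proof of Theorem~\ref{T:groups}]
The map $F$ is M\"obius by Propositions~\ref{P:rigid} and~\ref{P:groups}.

For commensurability we may assume that $\Gamma,\Gamma'\subseteq G$. Let $\Delta$ be the stabilizer of $\cP$ in $G$. It contains $\Gamma$ and $F^{-1}\Gamma'F$. Since $\cP$ is a closed discrete subset of $\cK$, the group $\Delta$ is closed, and its identity component $\Delta_0$ preserves each member of $\cP$.

By (a), every subgroup of finite index in $\Gamma$ acts minimally on $S$. Such a subgroup cannot preserve a member of $\cK$, so $\cP$ is infinite. Hence some sequence of members of $\cP$ converges to a single point. The set of all such limit points is closed and $\Gamma$-invariant, and so it equals $S$. It follows that $\Delta_0$ fixes $S$ pointwise. Thus $\Delta$ is discrete.

Choose a compact set $E\subseteq\cK$ for which the integral \eqref{eq:nu} is positive. This integral is finite. It equals $[\Delta:\Gamma]$ times the integral of the same function over $\Delta\backslash G$. Hence $[\Delta:\Gamma]<\infty$. The same argument applies to $F^{-1}\Gamma'F$.
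\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:klein}]
By Selberg's lemma we may assume that $\Gamma$ is torsion-free and preserves orientation. The manifold $\Gamma\backslash\Hy^3$ is topologically tame by \cite{Ag,CG}. If the limit set is the sphere, then its geodesic flow is ergodic by Canary's theorem \cite{Ca}. By the Hopf--Tsuji--Sullivan theorem this is equivalent to \eqref{eq:div}. So Theorem~\ref{T:groups} applies.

Conversely, suppose that the domain of discontinuity $\Omega$ is non-empty. No member $P$ of $\cP$ meets $\Omega$. Otherwise its hull would contain a ray whose unit neighborhood embeds in $\Gamma\backslash\Hy^3$, and this would violate the finite volume condition. So every quasiconformal map supported in a small disk in $\Omega$ preserves $\cP$. Such a map is M\"obius only if it is the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:random}]
By Proposition~\ref{P:random}, almost surely both patterns are equidistributed. On this event, Proposition~\ref{P:rigid} applies to all maps $F$ simultaneously.
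\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sharp}]
We work on the event that both patterns satisfy the second assertion of Proposition~\ref{P:random}. Let $F$ be quasiconformal with $F(\cP)\subseteq\cP'$. For almost every $x\in S$ we choose $g$, $g'$, and $A$ as in the proof of Proposition~\ref{P:rigid}.

By Lemma~\ref{L:transfer}, the pattern $F(\cP)$ has the tangent measure $\lambda A_*\cL$ at $g'$. The larger pattern $\cP'$ has the tangent measure $\lambda'\cL$ there. Both have normalization $c(T)=T$, and so
\begin{equation}\label{eq:dom}
\lambda A_*\cL\le\lambda'\cL .
\end{equation}

On pairs of points in $N$, the Liouville measure is a constant multiple of $\|y^{-1}z\|^{-2Q}dy\,dz$. Therefore, at a pair with $y^{-1}z=Av$,
\begin{equation}\label{eq:density}
\frac{dA_*\cL}{d\cL}=\frac{\|Av\|^{2Q}}{J_A^2\,\|v\|^{2Q}} .
\end{equation}
This function is continuous, and its maximum is $K(A)^2$. So \eqref{eq:dom} gives $K(A)^2\le\lambda'/\lambda$. As this holds for almost every $x$, the inequality follows.

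For sharpness, let $\lambda'\ge\lambda$, and choose a linear map $A$ with $K(A)^2=\lambda'/\lambda$. It is a quasiconformal map of $S$ with outer dilatation $K(A)$. Let $\cP$ be a Poisson process with intensity $\lambda\cL$. Then $A(\cP)$ is a Poisson process with intensity $\lambda A_*\cL$. By \eqref{eq:density}, the measure $\lambda'\cL-\lambda A_*\cL$ is non-negative. Let $\cP'$ be the union of $A(\cP)$ and an independent Poisson process with this intensity. Then $\cP'$ is a Poisson process with intensity $\lambda'\cL$. Both $\cP$ and $\cP'$ are ergodic invariant random patterns, and $A(\cP)\subseteq\cP'$.
\end{proof}

\begin{remark}
Let $Y=\Gamma\backslash X$ be a manifold of finite volume, and $\cP$ the set of lifts of finitely many primitive closed geodesics of total length $\ell$. A random translate of $\cP$ is an ergodic invariant random pattern. Its intensity is a universal multiple of $(\ell/\vol Y)\cL$, as one sees by computing the expected length in a unit ball of $X$. So if a quasiconformal map $F$ sends one such pattern into another, then
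\[
K(F)^2\le\frac{\ell'\,\vol Y}{\ell\,\vol Y'} .
\]
\end{remark}

\section{Patterns without an invariant measure}\label{S:det}

\noindent
Let $D\colon[1,\infty)\to[1,\infty)$ be a function. A pattern $\cP$ is \emph{$D$-sparse} if, for all $g\in G$ and $r\ge1$, at most $D(r)$ members of $g\cP$ lie in $B(0,r)$ and have diameter at least $1$. For example, a pattern of geodesics is sparse if the number of its geodesics that meet a unit ball of $X$ is uniformly bounded.

Let $R\ge1$. A pattern $\cP$ is \emph{$R$-spanning} if, for every $g\in G$ and every unit vector $e\in V$, some member of $g\cP$ lies in $B(0,R)$ and contains points $y,z$ with $\langle\pi(y)-\pi(z),e\rangle\ge1$.

\begin{proof}[Proof of Theorem~\ref{T:det}]
Let $x$, $g$, $g'$, $F_t$, and $A$ be as in Theorem~\ref{T:qc}\,(ii). After composing $g'$ with a dilation, we may assume that $J_A=1$. Set $\Lambda=\|L\|\ge1$, so that $K(A)=\Lambda^Q$. Let $e$ be a unit eigenvector of $L^*L$ for its largest eigenvalue. Then $|Lv|\ge\Lambda|\langle v,e\rangle|$ for all $v\in V$.

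Fix $\rho\ge2R\Lambda$, and choose a maximal $2R$-separated set $y_1,\dots,y_l$ in $A^{-1}B(0,\rho)$. The balls $B(y_i,2R)$ cover $A^{-1}B(0,\rho)$, and $J_A=1$. Hence
\begin{equation}\label{eq:lower}
l\ge(\rho/2R)^Q .
\end{equation}

Choose $t$ so large that $d(F_t,A)<1/4$ on each ball $B(y_i,R)$. By the spanning condition, each of these balls contains a member $P_i$ of $a_tg^{-1}\cP$ on which $\langle\pi(\cdot),e\rangle$ varies by at least $1$. The balls are disjoint, so the sets $P_i$ are distinct. Moreover, $\Lambda\le\diam A(P_i)\le2R\Lambda$. It follows that the sets $F_t(P_i)$ are distinct members of $a_tg'^{-1}\cP'$, that they lie in $B(0,2\rho)$, and that
\[
\Lambda/2\le\diam F_t(P_i)\le3R\Lambda .
\]

Cover $B(0,2\rho)$ by at most $C_0(\rho/\Lambda)^Q$ balls of radius $\Lambda/2$, where $C_0$ depends only on $X$. Each set $F_t(P_i)$ meets one of these balls, and so lies in the concentric ball of radius $4R\Lambda$. We translate the center to $0$ and dilate by $2/\Lambda$. The sparseness of $\cP'$ then shows that at most $D(8R)$ of the sets belong to each ball. Thus
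\[
l\le C_0(\rho/\Lambda)^QD(8R).
\]
Together with \eqref{eq:lower}, this gives $K(A)=\Lambda^Q\le C_0(2R)^QD(8R)$.
\end{proof}

\begin{remark}\label{R:shear}
In the upper half-space model of $\Hy^{n+1}$, consider the geodesics with endpoints
\[
4^k\bigl(u+\tfrac14e_1\bigr)\quad\text{and}\quad4^k\bigl(u+\tfrac34e_1\bigr),
\qquad k\in\Z,\ u\in\Z^n .
\]
Their union is coarsely dense.

They also form a sparse pattern. The first coordinate of an endpoint of level $k$ is an odd multiple of $4^{k-1}$. So two distinct endpoints of levels $j\le k$ are at least $4^{j-1}$ apart, and different geodesics share no endpoint. A geodesic that meets the unit ball centered at $(y,h)$ has a level $k$ with $4^k\ge h/C$, and it has an endpoint within distance $Ch$ of $y$, where $C$ is an absolute constant. The number of such geodesics is therefore bounded.

This pattern is preserved by all the shears $y\mapsto y+jy_2e_1$, $j\in\Z$, and their dilatations are unbounded. So the spanning condition in Theorem~\ref{T:det} cannot be replaced by coarse density.
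\end{remark}

\end{document}
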